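\documentclass[11pt,oneside,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage{geometry}
\usepackage[colorlinks=true,linktocpage=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcounter{para}[subsection]
\renewcommand{\thepara}{(\thesubsection.\arabic{para})}
\newcommand{\para}{\par\bigskip\noindent\refstepcounter{para}\thepara\quad}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\mA}{\mathscr A}
\newcommand{\mF}{\mathscr F}
\newcommand{\mG}{\mathscr G}
\newcommand{\mL}{\mathscr L}
\newcommand{\mN}{\mathscr N}
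\newcommand{\mR}{\mathscr R}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Id}{Id}

\title{Neck-stretching and negative Einstein metrics\\ on simply connected five-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
\noindent We construct Einstein metrics of negative scalar curvature on closed simply connected $5$-manifolds, including the connected sums of $k$ copies of $S^2\times S^3$ for $k=9,13,17,\ldots$ These connected sums therefore carry Einstein metrics of both signs. Moreover, their negative Einstein metrics fall into infinitely many components of the moduli space. We start from a $\Z_2$-quotient of the product of a hyperbolic $3$-manifold with a hyperbolic surface, and resolve its singular circles by Eguchi--Hanson spaces of varying size. The obstruction to this gluing is cancelled by stretching a Margulis tube, inside which Eguchi--Hanson spaces of opposite orientations come close to each other. As the depth $T$ of the tube goes to infinity, we invert the linearised operator modulo a substitute cokernel with a loss polynomial in $T$, and reduce the problem to a non-degenerate system of two equations.
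\end{abstract}

{\small\tableofcontents}

\section{Introduction and motivation}

The subject of this paper is the existence of Einstein metrics with negative scalar curvature on closed manifolds. There are few known sources of such metrics. The classical ones are the locally symmetric spaces and the K\"ahler--Einstein metrics of Aubin and Yau \cite{aubin,yau}. Gluing methods have added the Dehn fillings of Anderson and Bamler \cite{anderson,bamler}, and the branched covers of hyperbolic manifolds of Fine--Premoselli and Hamenst\"adt--J\"ackel \cite{fp,hj}. Apart from the K\"ahler ones, all these examples have infinite fundamental group. To the best of our knowledge, it has remained open whether a closed simply connected Einstein manifold of negative scalar curvature can fail to be K\"ahler, and in particular whether it can have odd dimension. By contrast, simply connected examples of positive scalar curvature abound, in dimension five \cite{kollar} and now also in dimension four \cite{ozuch26,chustern}.

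A related question, considered by Besse \cite{besse}, is whether a closed manifold determines the sign of the Einstein constant. This holds in dimensions two and three. Catanese and LeBrun \cite{cl} showed that it fails in dimensions $8,12,16,\ldots$ Their metrics are K\"ahler, and we are not aware of any earlier counterexample of odd dimension, or of dimension less than eight.

We answer both questions in dimension five, which is the lowest odd dimension in which they arise. We prove that $\#k(S^2\times S^3)$ admits infinitely many Einstein metrics of negative scalar curvature whenever $k\geq 9$ and $k\equiv 1 \pmod 4$. By a theorem of Koll\'ar \cite{kollar}, the same manifolds admit Einstein metrics of positive scalar curvature.

Our metrics resolve an orbifold modelled on $\HH^3\times\HH^2$, whose underlying space is simply connected and whose singularities are of type $\C^2/\pm1$ along circles. Biquard \cite{biquard} discovered that the curvature of an Einstein orbifold obstructs its resolution by Eguchi--Hanson spaces; see also \cite{mv,ozuch22,yao}. Brendle and Kapouleas \cite{bk}, studying a question of Page, computed a second obstruction, created by the interaction of Eguchi--Hanson spaces with opposite orientations. We find a geometry in which these two obstructions balance each other. As in the construction of Joyce--Karigiannis \cite{jk}, the size of the Eguchi--Hanson spaces varies along the singular set.

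\bigskip
The analysis follows the approach to neck-stretching problems developed by Langlais \cite{langlais}. His idea is that one may work at a critical weight on a neck of length $T$, since this only costs a power of $T$ while the errors decay exponentially. The equation is then solved modulo a substitute cokernel, a notion going back to Kapouleas \cite{kapouleas}. The obstructions are read off from a pairing between solutions of the model equation on the neck, defined with a cutoff function \cite[\S3.2]{langlais}, and their vanishing forms a finite-dimensional \emph{characteristic system} \cite[\S4.2]{langlais}. Our necks are not cylindrical and our characteristic system is non-linear, so we transplant this method and prove all the estimates that it requires.

\bigskip\noindent\textbf{Organisation of the paper.} Section \ref{sec:setup} introduces the orbifolds and their resolutions, and the results are stated in \S\ref{sub:results}. In Section \ref{sec:neck} we describe the singular set in the neck and identify the resolved manifolds. Section \ref{sec:models} contains the pairing and the linear analysis on the model spaces. The Einstein metrics are constructed in Section \ref{sec:construction}.

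\section{Setup and discussion of results}\label{sec:setup}

The construction depends on an integer $p\geq2$, which is fixed, and on an integer $n$, which is always assumed to be large. We put $T=\log n$. The positive constants $c,C$, and those implicit in the notations $O(\cdot)$ and $\asymp$, depend only on $p$. We write
\[
A\lesssim B \quad\text{if}\quad A\leq CT^{C}B .
\]
We also fix a smooth function $\chi:\R\to[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\subsection{The gluing problem}

\para Let $m=2p+2$ and let $\Sigma$ be the hyperelliptic curve of genus $p$ branched over the $m$-th roots of unity, with its metric of curvature $-2$. Denote by $\iota$ the hyperelliptic involution, and by $G$ the group generated by $\iota$ and a lift of the rotation of order $m$. This group is transitive on the $m$ fixed points of $\iota$. The map $\Sigma\to\Sigma/G\simeq S^2$ has three branch values, so that $\Sigma$ has no non-zero $G$-invariant holomorphic quadratic differential.

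\para\label{par:filling} Let $X=X_n$ be the integral homology sphere obtained by $1/n$ surgery on the figure-eight knot. A strong inversion of the knot extends to an orientation-preserving involution $\tau$ of $X$, which reverses the core $\sigma$ of the surgery, and $X/\tau\simeq S^3$ \cite{montesinos}. By Smith theory, the fixed set of $\tau$ is a single circle $\gamma$.

We shall use the following consequences of the hyperbolic Dehn filling theorem; see \cite{thurston,nz}, and \cite{dm} for the orbifold version. The manifold $X$ has a metric of curvature $-1$ for which $\tau$ is an isometry and $\sigma$ is the shortest closed geodesic. Furthermore:
\begin{enumerate}
\item[(a)] The logarithmic holonomies $\mathfrak m,\mathfrak l\in\C$ of the meridian and longitude of the knot satisfy $\mathfrak m+n\mathfrak l=\pm2\pi i$, and $\mathfrak m/\mathfrak l$ converges to a non-real number. With a suitable choice of sign, $\mathfrak l=\ell+i\theta$ is the complex length of $\sigma$. In particular
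\[
\ell\asymp n^{-2},\qquad |\theta|\asymp n^{-1}.
\]
\item[(b)] For any large enough constant $C$, the tube of radius $T-C$ around $\sigma$ is embedded. On its complement the injectivity radius is bounded below, and the diameter of the complement is bounded above.
\item[(c)] If $X_\infty$ is the hyperbolic knot complement, then $\Vol(X_\infty)-\Vol(X_n)\asymp n^{-2}$.
\end{enumerate}
We refer to the tube in (b) as the \emph{neck}.

\para The involution $(\tau,\ι)$ of $X\times\Sigma$ defines an orbifold
\[
O=(X\times\Sigma)/\Z_2,
\]
whose product metric $g_0$ satisfies $\Ric(g_0)=-2g_0$. Its singular set consists of $m$ copies of $\gamma$, and we denote by $r$ the distance to this set.

Orient $X$ and $\gamma$, and let $s$ be the arclength along $\gamma$. Near a singular circle we have coordinates $(s,x)$, where $x=(w,z)\in\C^2/\pm1$, in which
\begin{equation}\label{eq:fermi}
g_0=\left(\frac{4+|w|^2}{4-|w|^2}\right)^2ds^2+\frac{|dw|^2}{(1-|w|^2/4)^2}+\frac{|dz|^2}{(1-|z|^2/2)^2}.
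\end{equation}
Here $z$ is a holomorphic coordinate on $\Sigma$ and $(s,w)$ are positively oriented coordinates on $X$. Going once around $\gamma$ multiplies $w$ by a unit complex number. Note that reversing the orientation of $\gamma$ would replace $w$ by $\bar w$.

Let $Z$ be the blow-up of $\C^2/\pm1$ at the origin. Replacing $\C^2/\pm1$ by $Z$ along each singular circle, we obtain a smooth closed $5$-manifold $M$ with a map $M\to O$. The action of $G$ on $\Sigma$ induces actions on $O$ and $M$.\subsection{Eguchi--Hanson metrics and the substitute kernel}

\para Write the Euclidean metric of $\C^2\setminus\{0\}$ as $e_0=e'+e''$, where $e'$ is its restriction to the complex line through $x$ and $e''$ its restriction to the orthogonal line. For $\zeta>0$, the Eguchi--Hanson metric is
\[
e_\zeta=\exp(-\phi)\,e'+\exp(\phi)\,e'',\qquad \phi=\tfrac12\log\left(1+\zeta^2|x|^{-4}\right).
\]
This is a smooth family of hyperk\"ahler metrics on $Z$, with length scale $\zeta^{1/2}$ and with the Euclidean volume form. At infinity,
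\begin{equation}\label{eq:H}
e_\zeta=e_0+\zeta^2H+O(\zeta^4|x|^{-8}),\qquad H=\frac{e''-e'}{2|x|^4},
\end{equation}
and this expansion may be differentiated. Put $D_\zeta=\exp(\phi)e''-\exp(-\phi)e'$, a trace-free tensor with $|D_\zeta|^2=4$. Then
\begin{equation}\label{eq:o}
o=\del_\zeta e_\zeta=\frac{\zeta}{|x|^4+\zeta^2}\,D_\zeta \qquad\text{satisfies}\qquad \int_Z|o|^2=\pi^2 .
\end{equation}

\para\label{par:kernel} Let $\Delta_L$ denote the Lichnerowicz Laplacian and $\delta^*$ the symmetrised covariant derivative of $1$-forms. The linearisation of the Ricci curvature is
\[
L=\tfrac12\Delta_L+\delta^*\left(\dv-\tfrac12d\tr\right).
\]
The following facts about $(Z,e_\zeta)$ are standard \cite{biquard,mv}. The operator $\Delta_L$ is non-negative. The solutions of $\Delta_Lh=0$ which decay like a negative power of $|x|$ form a space of dimension three. They are trace-free and divergence-free, and are obtained by composing the $L^2$ harmonic $2$-form of $Z$ with the parallel $2$-forms. The tensor $o$ corresponds to the K\"ahler form.

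The involution $\iota(w,z)=(w,-z)$ preserves the K\"ahler form and the $L^2$ harmonic form, and changes the sign of $dw\wedge dz$. Hence \emph{the $\iota$-invariant decaying solutions are the multiples of $o$.} We shall only work with $G$-invariant tensors. The substitute kernel and cokernel will then both consist of the products of a cutoff of $o$ with a function on $\gamma$.

\para If $\zeta$ is a positive function of $s$, we consider the metric $\hat g=ds^2+e_{\zeta(s)}$. As $o$ is trace-free and divergence-free, the Gauss and Codazzi equations give
\begin{equation}\label{eq:ricmodel}
\Ric(\hat g)=-\tfrac12(\del_s^2\phi)D_\zeta-(\del_s\phi)^2ds^2,\qquad
\del_s^2\phi=\frac{\zeta\zeta''}{|x|^4+\zeta^2}+\frac{(\zeta')^2(|x|^4-\zeta^2)}{(|x|^4+\zeta^2)^2}.
\end{equation}
The term containing $\zeta''$ is $-\frac12\zeta''o$. Since $\int_0^\infty(y-\zeta^2)(y+\zeta^2)^{-3}dy=0$, we have
\begin{equation}\label{eq:ricpair}
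\int_Z\langle\Ric(\hat g),o\rangle=-\frac{\pi^2}{2}\zeta'' .
\end{equation}

\subsection{Results and strategy}\label{sub:results}

\para The main result is that the resolution $M$ is Einstein when the neck is long.

\begin{thm}\label{thm:main}
For every $p\geq2$ and every large enough $n$, the manifold $M$ admits a smooth metric $g$ with $\Ric(g)=-2g$, such that
\[
\left|\Vol(M,g)-\tfrac12\Vol(X_n)\Vol(\Sigma)\right|\lesssim n^{-3}.
\]
\end{thm}

Although the orbifold depends on $n$, the manifold does not. Let $S^2\tilde\times S^3$ denote the non-trivial $S^3$-bundle over $S^2$.

\begin{prop}\label{prop:topology}
Let $k=2p+3$. Then $M$ is diffeomorphic to $\#k(S^2\times S^3)$ if $p$ is odd, and to $(S^2\tilde\times S^3)\,\#\,(k-1)(S^2\times S^3)$ if $p$ is even.
\end{prop}

\begin{cor}
Let $k\geq9$ with $k\equiv1\pmod4$. Then $\#k(S^2\times S^3)$ admits Einstein metrics of positive scalar curvature and Einstein metrics of negative scalar curvature. The latter occupy infinitely many connected components of the moduli space.
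\end{cor}

\begin{proof}
Positive Einstein metrics exist on $\#k(S^2\times S^3)$ for all $k\geq6$ \cite{kollar}. By fact (c) of \ref{par:filling}, the volumes of the metrics of Theorem \ref{thm:main} converge to $\frac12\Vol(X_\infty)\Vol(\Sigma)$ and are strictly smaller than this limit. Thus they take infinitely many values. The volume of a metric normalised by $\Ric=-2g$ is locally constant on the moduli space \cite[Ch.~12]{besse}.
\end{proof}

\begin{cor}
Closed simply connected Einstein manifolds of negative scalar curvature exist in dimension $5$ and in every odd dimension $\geq9$.
\end{cor}

\begin{proof}
Take the product of $M$ with a smooth projective hypersurface of large degree and complex dimension at least two, endowed with its Aubin--Yau metric.
\end{proof}

\begin{rem}
The metrics of Theorem \ref{thm:main} are neither reducible nor locally symmetric, and so their holonomy is $SO(5)$ by Berger's classification. Our argument does not cover dimension seven.
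\end{rem}

\para Let us outline the proof of Theorem \ref{thm:main}. We glue the metrics $e_{\zeta(s)}$ along the singular circles, and treat the function $\zeta$ as an unknown. Using the pairing of \S\ref{sub:pairing}, we shall find that the obstruction is, to leading order,
\begin{equation}\label{eq:outline}
-\zeta''+4\zeta-16\,\zeta\sum_j\frac{\zeta_j^2}{|w_j|^6}.
\end{equation}
The term $4\zeta$ comes from the curvature of $O$. The sum runs over the nearby strands of $\gamma$ which travel in the opposite direction; they lie at distance $|w_j|$ and carry the parameters $\zeta_j$. Without this sum, \eqref{eq:outline} could not vanish for a positive function on a circle.

The geodesic $\gamma$ crosses the neck twice, at points $s_1,s_2$, and we show that it does so in opposite directions. The sum then concentrates at these two points, away from which $\zeta$ decays like $e^{-2|s-s_i|}$. Write $\zeta(s_i)=y_i\zeta_*$, for a suitable scale $\zeta_*\asymp n^{-11/2}$. Matching the jumps of $\zeta'$ gives the characteristic system
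\begin{equation}\label{eq:char}
y_1=y_1y_2^2,\qquad y_2=y_2y_1^2,
\end{equation}
which has the non-degenerate solution $(1,1)$. All the errors in this description will be bounded by negative powers of $n=e^T$, while the linear estimates only lose powers of $T$.

\section{Geometry of the neck and topology of the resolution}\label{sec:neck}

\subsection{The singular set in the neck}

\para Let $t$ be the distance to $\sigma$ in $X$, and define $\varpi=e^{-t}$. We also regard $\varpi$ as a function on $O$ and on $M$. In the neck, each level set $\{t=\mathrm{const}>0\}$ is the torus $\C/\Lambda$, where $\Lambda=\Z\mathfrak m+\Z\mathfrak l$, with the real direction scaled by $\cosh t$ and the imaginary direction by $\sinh t$. The generators of $\Lambda$ and its shortest vector have length $\asymp n^{-1}$. These tori therefore have diameter $O(e^t/n)$, which we may assume to be less than $\frac12$.

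\begin{lem}\label{lem:neck}
\begin{enumerate}
\item[(i)] We have $\varpi\geq c/n$, $r\leq C$ and $\int_X\varpi^2\lesssim n^{-2}$. On the unit ball of $\HH^3$ centred at a lift of $y\in X$, the covering map is at most $Cn^2\varpi(y)^2$-to-one.
\item[(ii)] The geodesic $\gamma$ crosses $\sigma$ orthogonally at two points $s_1,s_2$, which cut $\gamma$ into two arcs of length $2T+O(1)$. Along $\gamma$ we have $\varpi\asymp e^{-|s-s_1|}+e^{-|s-s_2|}$.
\end{enumerate}
\end{lem}

\begin{proof}
As $\tau$ reverses $\sigma$, its fixed set in the neck consists of two diameters. The product of the half-turns about two distinct lifts of $\gamma$ is a non-trivial deck transformation. Therefore, outside the neck, $\gamma$ has an embedded tubular neighbourhood of definite radius, and its length there is bounded. This gives (ii), and together with the bound on the diameter of the tori it gives $r\leq C$.

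The tori have area $2\pi\ell\sinh t\cosh t$. With fact (b), this implies the bounds on $\varpi$ and its integral, as well as $\Vol B(y,1)\geq cn^{-2}\varpi(y)^{-2}$. If some point has $N$ preimages in the unit ball around a lift of $y$, then every point of $B(y,1)$ has at least $N$ preimages in the ball of radius $3$. Hence $N\Vol B(y,1)\leq C$.
\end{proof}

\para Fix $i\in\{1,2\}$, a lift $\tilde\sigma\subset\HH^3$ of $\sigma$, and a lift $\gamma_0$ of $\gamma$ crossing $\tilde\sigma$ above $s_i$. For $u\in\R$, let $A^u$ be the screw motion along $\tilde\sigma$ with complex length $u\mathfrak l$. The lifts of $\gamma$ which enter the neck around $\tilde\sigma$ are the geodesics
\[
\gamma_j=A^{j/2}\gamma_0,\qquad j\in\Z .
\]
They cross $\tilde\sigma$ above $s_i$ if $j$ is even and above $s_{3-i}$ if $j$ is odd. Each of them inherits an orientation from $\gamma$. The next lemma is the reason for choosing $1/n$ surgeries.

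\begin{lem}\label{lem:orientation}
The map $A^{j/2}:\gamma_0\to\gamma_j$ preserves the orientations if $j$ is even and reverses them if $j$ is odd.
\end{lem}

\begin{proof}
As $A$ is a deck transformation, it suffices to treat $j=1$. The involution $\tau$ has four fixed points on the boundary $\C/\Lambda$ of the neck. They are joined in pairs by the two arcs of $\gamma$ in the knot exterior, and the ends of each arc differ by the same half-period.

The involution extends to the Dehn filling along any slope $v$. In the new solid torus it fixes two arcs, whose ends differ by $v/2$. For $v=\mathfrak m$ and $v=\mathfrak m+\mathfrak l$ the filling is a homology sphere, so that the fixed set is connected. Hence the half-period above is neither $\mathfrak m/2$ nor $(\mathfrak m+\mathfrak l)/2$, and must be $\mathfrak l/2$. In other words, when $\gamma$ leaves the neck through an end of $\gamma_0$, it comes back in through the image of that end under $A^{1/2}$.
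\end{proof}

Two length scales will be used throughout:
\[
d_0=\ell/10\asymp n^{-2},\qquad R=n^{-3/2}.
\]

\begin{lem}\label{lem:lifts}
\begin{enumerate}
\item[(i)] Distinct lifts of $\gamma$ are at distance at least $5d_0$. If a point of $\HH^3$ is within $10R$ of two lifts, then $t=O(n^{-1/2})$ at this point. For $a\leq10R$, the number of lifts within distance $a$ of any point is $O(1+a/\ell)$.
\item[(ii)] Use the coordinates $(s,w)$ around $\gamma_0$, with $\tilde\sigma$ along the real $w$-axis, and put $w_j(s)=\frac j2\left(\ell\pm i\theta(s-s_i)\right)$, where the sign depends on the orientations. For $|s-s_i|=O(n^{-1/2})$, $|w|\leq2d_0$ and $0<|j|=O(n^{1/2})$ we have
\[
A^{-j/2}(s,w)=\left(s+O(n^{-1/2}),\ w-w_j(s)+O(n^{-1/2}|w_j(s)|)\right).
\]
In this region the differential of $A^{-j/2}$ is $\Id+O(n^{-1/2})$ and its second derivatives are bounded.
\end{enumerate}
\end{lem}

\begin{proof}
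The product of the half-turns about two lifts translates by twice their distance, which is therefore at least $\ell/2$. If both lifts pass within $10R$ of a point, the product moves this point by $O(R)$. The point then lies in the neck, and $n^{-1}\sinh t=O(R)$. The last claim of (i) holds because the $\gamma_j$ lie in planes orthogonal to $\tilde\sigma$ with spacing $\ell/2$.

At distance $a\leq1$ from the crossing point, the Killing field generating $A^u$ differs from the corresponding Euclidean screw field by $O(\ell a^2+|\theta|a^3)$, and this estimate may be differentiated. In (ii) we have $a=O(n^{-1/2})$ and $j\theta=O(n^{-1/2})$, and the claims follow by integration.
\end{proof}

In particular, the tubes $\{|x|\leq2d_0\}$ around the singular circles are embedded.

\subsection{Proof of Proposition \ref{prop:topology}}

\para The spaces $X/\tau$ and $\Sigma/\iota$ are spheres, so their orbifold fundamental groups are generated by half-turns. Let $a,a'$ be half-turns in the first group and $b$ a half-turn in the second. The pair $(a,b)$ belongs to the orbifold fundamental group of $O$ and has a fixed point in $\HH^3\times\HH^2$. The products $(a,b)(a',b)=(aa',1)$ generate $\pi_1(X)$, and similarly for $\pi_1(\Sigma)$. Hence the orbifold fundamental group of $O$ is generated by elements with fixed points, and the underlying space of $O$ is simply connected \cite{armstrong}. The map $M\to O$ induces an isomorphism on the fundamental groups of the tubes, so $\pi_1(M)=1$ by van Kampen's theorem.

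\para Consider the natural map $M\to X/\tau\times\Sigma/\iota=S^3\times S^2$. The composite $M\to S^2$ has $m$ singular fibres $Y_l\cup E_l$. Here $Y_l\simeq S^3$, and the exceptional set $E_l\simeq S^1\times S^2$ meets $Y_l$ along a circle $S^1\times\{\mathrm{pt}\}$. Their complement $U$ is a bundle over a punctured sphere whose fibre is the homology sphere $X$. Thus $H_2(U)=0$ and $H_1(U)\simeq\Z^{m-1}$. By duality, $H_2(M,U)\simeq\bigoplus_lH^3(Y_l\cup E_l)\simeq\Z^{2m}$. The exact sequence
\[
0\to H_2(M)\to\Z^{2m}\to\Z^{m-1}\to0
\]
shows that $H_2(M)$ is free of rank $m+1=k$.

\para Let $Y_0\simeq\gamma\times S^2$ be the proper transform of $\{w=0\}$. In the chart $(a,b)=(w^2,z/w)$ of $Z$, the map $M\to S^3\times S^2$ reads $(s,a,b)\mapsto(s,a,ab^2)$, and the other chart is symmetric. Its complex Jacobian has a simple zero along each of $Y_0$, $Y_l$ and $E_l$, and elsewhere the map is a local diffeomorphism. Pulling back a framing of $S^3\times S^2$, we see that $w_2(M)$ is the reduction modulo $2$ of
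\[
\xi=[Y_0]+\sum_{l=1}^m\left([Y_l]+[E_l]\right)\in H^2(M;\Z).
\]
Let $\eta$ be the pull-back of the generator of $H^2(S^2)$. Pulling back the classes of $\{z^2=0\}$ and $\{w^2=0\}$ gives $\eta=2[Y_l]+[E_l]$ and $0=2[Y_0]+\sum[E_l]$. Hence $2\xi=m\eta$, and as $H^2(M;\Z)$ is torsion-free, $\xi=(p+1)\eta$. The class $\eta$ has degree one on the spheres $\{\mathrm{pt}\}\times S^2\subset Y_0$, so $M$ is spin exactly when $p$ is odd.

By the theorems of Smale and Barden \cite{smale,barden}, a closed simply connected $5$-manifold with free homology is determined by its second Betti number and by whether it is spin. This proves the proposition. \qed

\section{Analysis on the model spaces}\label{sec:models}

In \S\ref{sub:pairing} we compute the pairing which measures the obstructions. The two other parts concern the linearised operator on $\R\times Z$ and on $O$.

\subsection{A pairing between model solutions}\label{sub:pairing}

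\para Here we work on Euclidean $\R^4=\C^2$, with $\Delta=\sum\del_a^2$ and $\chi_0=\chi(|x|/d_0)$. A symmetric tensor splits as $q=q^++q^-$ into its invariant and anti-invariant parts under the complex structure $I$. The tensor $H$ of \eqref{eq:H} can be written
\begin{equation}\label{eq:Hhess}
H=-\tfrac14\left(\Hess|x|^{-2}\right)^+,
\end{equation}
and it is harmonic, trace-free and divergence-free away from the origin. For a symmetric tensor $q$ and a function $f$, define
\begin{equation}\label{eq:B}
B(q,f)=\int_{d_0\leq|x|\leq2d_0}\langle q,L^*(\chi_0H)\rangle-\tfrac12f\dv\dv(\chi_0H).
\end{equation}
This is the counterpart of the pairing of \cite[\S3.2]{langlais}. The function $f$ stands for the coefficient of $ds^2$: the linearised Ricci curvature of $q+fds^2$ on $\R\times\R^4$ restricts to $Lq-\frac12\Hess f$ on $\R^4$.

\begin{lem}\label{lem:pairing}
Suppose that $q,f$ are smooth on $\{|x|\leq2d_0\}$ and satisfy $Lq-\frac12\Hess f=\lambda e_0$ for a constant $\lambda$. Then
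\[
B(q,f)=\pi^2\left(\lambda+\tfrac14\Delta(\tr q+f)-\tfrac12\dv\dv q^-\right)(0).
\]
\end{lem}

\begin{proof}
Extend $H$ across the origin by reading \eqref{eq:Hhess} in the sense of distributions. We have $\Delta|x|^{-2}=-4\pi^2\delta_0$, where $\delta_0$ is the Dirac mass, and $\dv(\Hess u)^+=\frac12d\Delta u$ for any $u$. Therefore
\[
\tr H=\pi^2\delta_0,\qquad \dv H=\tfrac{\pi^2}2d\delta_0,\qquad \Delta H=\pi^2(\Hess\delta_0)^+ .
\]
As $L^*H=-\frac12\Delta H+\delta^*\dv H-\frac12(\dv\dv H)e_0$, it follows that
\[
L^*H=\tfrac{\pi^2}2(\Hess\delta_0)^--\tfrac{\pi^2}4(\Delta\delta_0)e_0,\qquad \dv\dv H=\tfrac{\pi^2}2\Delta\delta_0 .
\]
Pairing the equation with $\chi_0H$, we obtain
\[
\pi^2\lambda=B(q,f)+\tfrac{\pi^2}2\dv\dv q^-(0)-\tfrac{\pi^2}4\Delta(\tr q+f)(0).\qedhere
\]
\end{proof}

Let $\bar H$ be the pull-back of $H$ by $(w,z)\mapsto(\bar w,z)$. It is the leading term of an Eguchi--Hanson metric with the opposite orientation.

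\begin{cor}\label{cor:pairing}
\begin{enumerate}
\item[(i)] If $q+fds^2$ is the quadratic term in the Taylor expansion of \eqref{eq:fermi}, then $B(q,f)=2\pi^2$.
\item[(ii)] Let $x_1=(w_1,0)$ with $|w_1|>2d_0$. Then
\[
B\big(H(\cdot-x_1),0\big)=0,\qquad B\big(\bar H(\cdot-x_1),0\big)=-8\pi^2|w_1|^{-6}.
\]
\end{enumerate}
\end{cor}

\begin{proof}
In (i) we have $f=|w|^2$ and $q=\frac12|w|^2|dw|^2+|z|^2|dz|^2$. Thus $\lambda=-2$, $q^-=0$ and $\Delta(\tr q+f)=16$.

In (ii) we have $\lambda=0$ and $\tr q=0$, and the first value vanishes because $H^-=0$. Let $\bar I$ be the complex structure with coordinates $(\bar w,z)$. Taking the Hessian of a function, then the $\bar I$-invariant part, then the $I$-anti-invariant part and finally $\dv\dv$ defines an operator with symbol
\[
\tfrac14\left(|v|^4-\langle Iv,\bar Iv\rangle^2\right)=|v_w|^2|v_z|^2 .
\]
Hence $\dv\dv\bar H^-=-\frac14\Delta_w\Delta_z|x|^{-2}$. On $\{z=0\}$ this equals $\Delta_w|w|^{-4}=16|w|^{-6}$.
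\end{proof}

\subsection{Decaying solutions on $\R\times Z$}

\begin{lem}\label{lem:liouville}
Endow $\R\times Z$ with the metric $ds^2+e_\zeta$, where $\zeta$ is constant. Let $h$ be an $\iota$-invariant symmetric tensor of class $C^2$ such that $(1+|x|)^{3/2+l}|\nabla^lh|$ is bounded for $l\leq2$. Suppose that $\Delta_Lh=\kappa(s)o$ for some function $\kappa$, and that $\int_{\{s\}\times Z}\langle h,o\rangle=0$ for all $s$. Then $h=0$.
\end{lem}

\begin{proof}
Write $\Delta_L=-\del_s^2+\Delta^Z$. The operator $\Delta^Z$ acts as the Lichnerowicz Laplacian of $Z$ on the component tangent to $Z$, and as $\nabla^*\nabla$ on the other components. In particular it is non-negative. Integrating the equation against $o$ on each slice gives $\kappa=0$.

By scaled interior estimates, the decay assumption now holds for derivatives of all orders. Thus $v=\del_sh$ is square-integrable on the slices, and $N(s)=\int_Z|v|^2$ is bounded. Moreover
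\[
N''=2\int_Z|\del_sv|^2+2\int_Z\langle\Delta^Zv,v\rangle\geq2\int_Z|\del_sv|^2 .
\]
A bounded convex function on $\R$ is constant, so that $\del_s^2h=0$. Being bounded, $h$ is independent of $s$. Its components involving $ds$ vanish by the maximum principle. The remaining one is a multiple of $o$ by \ref{par:kernel}, and is orthogonal to $o$.
\end{proof}

\subsection{Estimates on the orbifold}

\para Let $P_0=\Delta_L+4=\nabla^*\nabla-2\mathring R$ be the Einstein operator of $g_0$. The following is Koiso's argument \cite{koiso}, applied to each factor.

\begin{lem}\label{lem:gap}
For all $G$-invariant symmetric tensors $h$ on $X\times\Sigma$, we have $\int\langle P_0h,h\rangle\geq c\int|h|^2$.
\end{lem}

\begin{proof}
The operator preserves the splitting of $h$ into the traces along the two factors, the trace-free parts along the two factors, and the mixed part. On the traces it is $\nabla^*\nabla+4$. On the mixed part it is $\nabla^*\nabla$, which is at least $4$ by the Bochner formula for $1$-forms.

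On a closed $N$-manifold of curvature $-K$, a trace-free tensor satisfies $\mathring Rh=Kh$ and $\int|\nabla h|^2\geq NK\int|h|^2$, with equality only if $\dv h=0$ \cite[Ch.~12]{besse}. This gives the lower bound $1$ on the trace-free part along $X$. On $\Sigma$ the corresponding operator is non-negative, and its kernel consists of the real parts of holomorphic quadratic differentials. It therefore has a positive lower bound on $G$-invariant tensors, which we apply on each slice $\{y\}\times\Sigma$.
\end{proof}

\para We convert this into a pointwise estimate with weight $\varpi$. By Lemma \ref{lem:neck}, this is the critical weight for square-integrability along the neck. In the directions of $\Sigma$ the weight is constant, which is critical for the Laplacian of a punctured surface. Both facts produce powers of $T$. Put
\[
d=d_0\varpi,\qquad f_*=\varpi r^{-2}\left(1+(d/r)^{7/4}\right).
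\]

\begin{prop}\label{prop:outer}
Let $h$ be a $G$-invariant symmetric tensor of class $C^2$ on $X\times\Sigma$ such that $|P_0h|\leq f_*$. Then $|h|\lesssim\varpi$ on $\{r\geq d\}$.
\end{prop}

\begin{proof}
We lift to $\HH^3\times\HH^2$, where $\varpi$ and $d$ vary by bounded factors on unit balls. Let $r_\Sigma\leq r$ be the distance in $\Sigma$ to the fixed points of $\iota$. By Lemma \ref{lem:lifts}, a ball of radius $3d$ meets a bounded number of singular lines. As $r^{-15/4}$ is integrable in codimension four, the average of $f_*$ over a ball of radius $d$ is at most $C\varpi(r_\Sigma+d)^{-2}$. Integrating this bound, we get
\begin{equation}\label{eq:ballint}
\int_{B(y,a)}f_*\leq CTa^3\varpi(y)\qquad\text{for } d(y)\leq a\leq1 .
\end{equation}

Choose a parametrix $Q$ for $P_0$ on $\HH^3\times\HH^2$ which commutes with isometries and whose kernel is supported within distance $1$ of the diagonal. This kernel is $O(\dist^{-3})$, and $P_0Q=\Id-S$ where $S$ has a bounded kernel with the same support. Let $f=P_0h$. Splitting the integral into $O(T)$ dyadic shells and using \eqref{eq:ballint}, we find $|Qf|\leq CT^2\varpi$ on $\{r\geq d\}$. Also $|Sf|\leq CT\varpi$ everywhere.

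The tensor $h'=h-Qf$ is $G$-invariant and satisfies $P_0h'=Sf$. Lemmas \ref{lem:neck} and \ref{lem:gap} give $\|h'\|_{L^2(X\times\Sigma)}\lesssim n^{-1}$. By Lemma \ref{lem:neck} again, the $L^2$-norm of $h'$ on a unit ball $B(y,1)$ of the universal cover is $\lesssim\varpi(y)$. Interior estimates then yield $|h'|\lesssim\varpi$.
\end{proof}

\section{Construction of the Einstein metrics}\label{sec:construction}

In \S\ref{sub:approx} we define a family of metrics $g_\zeta$ on $M$, and in \S\ref{sub:linear} we deform them into solutions of the Einstein equation modulo the substitute cokernel. The remaining obstruction is computed in \S\ref{sub:char} and removed in \S\ref{sub:proof}. All tensors on $M$ are assumed to be $G$-invariant, and the H\"older exponent is $\alpha=\frac14$.

\subsection{Approximate solutions}\label{sub:approx}

\para For $i=1,2$, let $\nu_i$ be the function on $\gamma$ which has integral $1$ and is proportional to
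\[
\chi(|s-s_i|)\left(\ell^2+\theta^2(s-s_i)^2\right)^{-3}.
\]
It is concentrated at scale $n^{-1}$ around $s_i$. Define a constant $\zeta_*>0$ by the identity
\begin{equation}\label{eq:zetastar}
16\,\zeta_*^2\sum_{j\text{ odd}}|w_j(s)|^{-6}=4\nu_i(s)\qquad\text{for }|s-s_i|\leq1 .
\end{equation}
Then $\zeta_*^2\asymp\ell^5|\theta|\asymp n^{-11}$.

If $|\gamma|$ is the length of $\gamma$, the Green's function of $-\del_s^2+4$ on $\gamma$ is $\mG(s)=\cosh(2|s|-|\gamma|)/(4\sinh|\gamma|)$, and $|\mG'|\leq2\mG$. Our first approximation to the unknown $\zeta$ is
\[
\zeta_0=4\zeta_*\,\mG*(\nu_1+\nu_2).
\]
By Lemma \ref{lem:neck}, it satisfies
\begin{equation}\label{eq:zetazero}
|\zeta_0'|\leq2\zeta_0,\qquad \zeta_0(s_i)=\zeta_*\left(1+O(n^{-1})\right),\qquad \zeta_0\asymp\eps^2,\quad\text{where }\ \eps=n^{-11/4}\varpi .
\end{equation}
Thus $\eps$ is the size of the Eguchi--Hanson spaces, and $d\asymp n^{3/4}\eps$.

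For a function $\kappa$ on $\gamma$, let
\[
\|\kappa\|_*=\sup_\gamma\ \varpi^{-1}\left(|\kappa|+\eps^\alpha[\kappa]_\alpha\right),
\]
where the H\"older seminorm at $s$ is taken on the interval of radius $\eps(s)$ around $s$. The set of admissible parameters is
\[
\mA=\left\{\zeta\in C^{2,\alpha}(\gamma)\ :\ |\zeta-\zeta_0|+|\zeta'-\zeta_0'|\leq n^{-1/10}\zeta_0,\ \ \|\zeta''\|_*\leq n^{-29/10}\right\}.
\]
It is convex, it is compact in $C^2(\gamma)$, and it contains $\zeta_0$ because $\|\zeta_0''\|_*=O(n\zeta_*)$. All the estimates below are uniform in $\zeta\in\mA$.

\para Let $\zeta\in\mA$. To each singular line in $\HH^3\times\HH^2$, labelled by an index $j$, we associate the tensor given in the coordinates \eqref{eq:fermi} of that line by
\[
a_j=\chi(|x|/R)\left(e_{\zeta(s)}-e_0\right).
\]
The sum $g_0+\sum_ja_j$ is locally finite and descends to the smooth part of $O$. In the tube $\{|x|\leq2d_0\}$ around the line of index $0$, it equals $\hat g+b$, where
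\begin{equation}\label{eq:b}
b=(g_0-ds^2-e_0)+\sum_{j\neq0}a_j .
\end{equation}
We define a $G$-invariant tensor of class $C^{2,\alpha}$ on $M$ by
\[
g_\zeta=\begin{cases}\hat g+\left(1-\chi(|x|^2/\zeta_0)\right)b&\text{in the tubes }\{|x|\leq2d_0\},\\ g_0+\sum_ja_j&\text{elsewhere.}\end{cases}
\]
The estimates below show that it is a Riemannian metric. We also let $\hat o$ be the tensor equal to $\chi_0\,o$ in each tube, where $o$ is taken with the parameter $\zeta(s)$, and to zero elsewhere.

\para Let $\rho=r+\eps$. The function $\zeta_0$ varies at scale $n^{-1}\gg R$, so the curvature of the smooth metric $g_{\zeta_0}$ and its derivatives are bounded at scale $\rho$. For a tensor $h$ and a point $y\in M$, we denote by $|h|_l(y)$ the scale-invariant norm
\[
\sum_{k\leq l}\rho(y)^k\sup|\nabla^kh|+\rho(y)^{l+\alpha}[\nabla^lh]_\alpha .
\]
It is computed for $g_{\zeta_0}$, after pulling back by the exponential map to the ball of radius $c\rho(y)$ in $T_yM$. The Schauder and interpolation inequalities hold on these balls with uniform constants. Finally, we put
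\[
W=\varpi\left((\eps/\rho)^{3/2}+n^{-9/8}\right)\asymp n^{-9/8}\varpi\left(1+(d/\rho)^{3/2}\right),\qquad \|h\|_l=\sup_M\frac{|h|_l}{W}.
\]
Since $|o|=O(\eps^2\rho^{-4})$, and since passing from scale $\eps$ to scale $\rho$ multiplies the H\"older seminorm by $O((\rho/\eps)^\alpha)$, we have
\begin{equation}\label{eq:kappao}
\rho^2|\kappa\hat o|_0\leq C\|\kappa\|_*\,\varpi(\eps/\rho)^{7/4}.
\end{equation}

Write $\mR(g)=\Ric(g)+2g$, and define the error term $E$ by
\begin{equation}\label{eq:E}
\mR(g_\zeta)=-\tfrac12\zeta''\hat o+E .
\end{equation}

\begin{lem}\label{lem:error}
\begin{enumerate}
\item[(i)] In the tubes, $|g_\zeta-\hat g|_2\leq Cn^{-3}\varpi$. Outside the tubes, $|g_\zeta-g_0|_2\leq Cn^{-3}\varpi$. On $\{r\geq\eps\}$, we have $|g_\zeta-g_0|_2\leq C\left((\eps/r)^{7/4}+n^{-3}\right)$.
\item[(ii)] $\|\rho^2E\|_0\leq Cn^{-3}$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $r_j$ be the distance to the line of index $j$, and put $u_j=\eps/r_j$. Where $u_j$ is bounded, \eqref{eq:H} and the definition of $\mA$ give
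\begin{equation}\label{eq:aj}
|a_j|_2\leq C\left(u_j^4+n^{-29/10}\varpi\,u_j^{7/4}\right),
\end{equation}
and this even holds for the norm at scale $r_j$. The second term accounts for $\zeta''$, as in \eqref{eq:kappao}. By Lemma \ref{lem:lifts}(i), for each exponent $k>1$ we have
\begin{equation}\label{eq:sum}
\sum_{d_0/2\leq r_j\leq3R}u_j^k\leq C(\eps/\ell)^k\leq Cn^{-3k/4}\varpi^k .
\end{equation}
The first term of \eqref{eq:b} is $O(r^2)$, and in the tubes $r^2=O(n^{-4})=O(n^{-3}\varpi)$. This proves (i).

For (ii), we must bound $\rho^2|E|_0$ by a multiple of
\[
n^{-3}W=n^{-3}\varpi(\eps/\rho)^{3/2}+n^{-33/8}\varpi .
\]
The function $\zeta'/\zeta$ is bounded in $C^\alpha$ at scale $\eps$. Hence \eqref{eq:ricmodel} gives
\begin{equation}\label{eq:modelerr}
\rho^2\left|\Ric(\hat g)+\tfrac12\zeta''o\right|_0\leq C\eps^2(\eps/\rho)^{7/4}.
\end{equation}
In the region $\{r\leq C\eps\}$ we have $W\asymp\varpi$, and the claim follows from \eqref{eq:modelerr} and (i).

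In the rest of $M$ we have $g_\zeta=g_0+\sum a_j$, and all the $a_j$ but one are small. As $\mR(g_0)=0$,
\[
\rho^2\Big|\mR(g_\zeta)-\sum_j\mR(g_0+a_j)\Big|_0\leq C\sum_{j\neq k}|a_j|_2|a_k|_2\leq Cn^{-3}\varpi\left((\eps/\rho)^{7/4}+n^{-3}\right),
\]
which is acceptable. In the coordinates of the line $j$, the metric $g_0$ differs from the flat one by $O(r_j^2)$. Thus $\mR(g_0+a_j)$ differs from $\Ric(ds^2+e_0+a_j)$ by at most the right-hand side of \eqref{eq:aj}, and the latter tensor equals $\Ric(\hat g)$ for $|x|\leq R$. Let $(\zeta''\hat o)_j$ be the part of $\zeta''\hat o$ supported around the line $j$. We obtain
\[
\rho^2\left|\mR(g_0+a_j)+\tfrac12(\zeta''\hat o)_j\right|_0\leq C\left(n^{-11/2}\varpi\,u_j^{7/4}+n^{-29/10}\varpi\,u_j^{7/4}\,\mathbf 1_{r_j\geq d_0/2}+u_j^4\,\mathbf 1_{r_j\geq R/2}\right),
\]
where the last two terms come from the cutoffs in $\hat o$ and in $a_j$. We sum this over the lines with $r_j\leq3R$. The first term contributes $O(n^{-3}W)$. By \eqref{eq:sum} the second one contributes $O(n^{-29/10-21/16}\varpi)$, and the third one contributes $O((R/\ell)(\eps/R)^4)=O(n^{-9/2}\varpi)$. Both are $O(n^{-33/8}\varpi)$.
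\end{proof}

\subsection{Solutions modulo the substitute cokernel}\label{sub:linear}

\para Let $P=\Delta_L+4$, where $\Delta_L$ is the Lichnerowicz Laplacian of $g_\zeta$. For a symmetric tensor $h$, define a function on $\gamma$ by
\[
\Pi h(s)=\int_{\{s\}\times Z}\langle h,\hat o\rangle .
\]
The integral is taken for the metric $e_{\zeta(s)}$, in any one of the $m$ tubes.

\begin{prop}\label{prop:inverse}
For every symmetric tensor $f$ of class $C^\alpha$, there exist a unique symmetric tensor $h$ of class $C^{2,\alpha}$ and a unique function $\kappa\in C^\alpha(\gamma)$ such that
\begin{equation}\label{eq:linear}
Ph-\kappa\hat o=f,\qquad \Pi h=0 .
\end{equation}
Moreover $\|h\|_2+\|\kappa\|_*\lesssim\|\rho^2f\|_0$.
\end{prop}

\begin{proof}
For a solution of \eqref{eq:linear}, put $N=\|h\|_2+\|\kappa\|_*$ and $F=\|\rho^2f\|_0$.

\medskip\noindent\emph{Step 1: reduction to a $C^0$-estimate.} In a tube, $Ph$ is the sum of $-g_\zeta^{ss}\del_s^2h$ and of terms containing at most one derivative in $s$. Let $\Pi'f=\Pi(f/g_\zeta^{ss})$. Integrating by parts along $Z$, we find
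\begin{equation}\label{eq:K}
\Pi'Ph=-(\Pi h)''+Kh,
\end{equation}
where $Kh$ is a sum of integrals of $h$ and $\nabla h$ over the slices. The coefficients of these integrals are respectively $O(\rho^{-4})$ and $O(\eps\rho^{-4})$, in $C^\alpha$ at scale $\eps$. As the integral of $W\rho^{-4}$ over a slice is $O(\varpi)$, we have $\|Kh\|_*\leq C\|h\|_1$. Likewise $\|\Pi'f\|_*\leq CF$, and $\Pi'\hat o$ is close to $\pi^2$ in $C^\alpha$ at scale $\eps$.

Consider the map $(h,\kappa)\mapsto(Ph-\kappa\hat o,\Pi h)$, with values in $C^\alpha\times C^{2,\alpha}(\gamma)$. Compose it with the isomorphism $(f,\psi)\mapsto(f,\Pi'f+\psi''-\psi)$. By \eqref{eq:K}, the result is a compact perturbation of the triangular map $(h,\kappa)\mapsto(Ph-\kappa\hat o,-\kappa\,\Pi'\hat o)$. It is therefore Fredholm of index zero, and it suffices to prove that $N\lesssim F$.

Applying $\Pi'$ to \eqref{eq:linear} gives $\|\kappa\|_*\leq C(F+\|h\|_1)$. By \eqref{eq:kappao}, the Schauder estimates and interpolation,
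\begin{equation}\label{eq:schauder}
N\leq C\Big(F+\sup_M|h|/W\Big).
\end{equation}

\medskip\noindent\emph{Step 2: the estimate near the exceptional set.} We claim that
\begin{equation}\label{eq:inner}
\sup_M|h|/W\leq C\Big(F+\sup_{r\geq d}|h|/W\Big).
\end{equation}
Otherwise, there is a sequence of solutions with $n\to\infty$ for which $\sup_M|h|/W=1$ and the terms in parentheses tend to zero. By \eqref{eq:schauder}, $N$ is bounded. The supremum is attained at a point $y$ with $r(y)<d(y)$. We divide $h$ and $\kappa$ by $W(y)$ and rescale distances by $\rho(y)^{-1}$. Along a subsequence, the tensors converge in $C^2_{\mathrm{loc}}$ to a non-zero limit $h_\infty$. By Lemma \ref{lem:error}(i) and the definition of $\mA$, one of the following occurs.

If $\rho(y)/\eps(y)$ is bounded, the limit space is $\R\times Z$ with a product metric. The constraint $\Pi h=0$ passes to the limit, since the part of the integral where $\rho\geq A\eps$ is, after rescaling, $O(A^{-3/2}+Tn^{-9/8})$. Thus $h_\infty$ satisfies the assumptions of Lemma \ref{lem:liouville}, a contradiction.

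If $\rho(y)/\eps(y)\to\infty$, the limit metric is flat and the term $\kappa\hat o$ disappears by \eqref{eq:kappao}. The components of $h_\infty$ lift to harmonic functions on an open subset of $\R\times(\R^4\setminus\{0\})$. They are $O(|x|^{-3/2})$ near the axis, and so they extend harmonically across it. When $\rho(y)/d(y)\to0$, they are entire and $O(|x|^{-3/2})$ everywhere, and they vanish by the mean value property. When $\rho(y)\asymp d(y)$, they are defined on the limit of the region $\{r<2d\}$ and vanish on the limit of $\{d<r<2d\}$, so they vanish by analyticity. This proves \eqref{eq:inner}.

\medskip\noindent\emph{Step 3: the estimate on the orbifold.} Let $r_1=n^{3/8}\zeta_0^{1/2}$, so that $r_1\asymp n^{3/8}\eps\asymp n^{-3/8}d$. We regard $\tilde h=(1-\chi(|x|/r_1))h$ as a tensor on $X\times\Sigma$. On its support, \eqref{eq:kappao} and Lemma \ref{lem:error}(i) give
\[
|P_0h|\leq|f|+|\kappa\hat o|+|(P-P_0)h|\leq C\left(F+n^{-3/32}N\right)r^{-2}W,
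\]
and $r^{-2}W\leq Cn^{-9/8}f_*$. The commutator of $P_0$ with the cutoff contributes $O(Nr^{-2}W)$ in a region where $r\asymp r_1$, and there $r^{-2}W\asymp n^{-3/32}n^{-9/8}f_*$. Proposition \ref{prop:outer} therefore yields
\[
\sup_{r\geq d}|h|/W\lesssim F+n^{-3/32}N .
\]
With \eqref{eq:schauder} and \eqref{eq:inner}, this gives $N\lesssim F+n^{-3/32}N$. The last term can be absorbed, because $n^{-3/32}$ decays exponentially in $T$.
\end{proof}

\para We now consider the Einstein equation in the Bianchi gauge. Define
\[
\Phi(h)=\mR(g_\zeta+h)+\delta^*_{g_\zeta+h}\beta,\qquad \beta=-\dv_{g_\zeta}h+\tfrac12d\tr_{g_\zeta}h .
\]

\begin{prop}\label{prop:nonlinear}
For each $\zeta\in\mA$, there is a unique pair $(h,\kappa)$ with $\|h\|_2\leq n^{-2}$ and $\Pi h=0$ such that
\begin{equation}\label{eq:nonlinear}
\Phi(h)=\tfrac12(\kappa-\zeta'')\,\hat o .
\end{equation}
It satisfies $\|h\|_2+\|\kappa\|_*\lesssim n^{-3}$. The map $\zeta\mapsto\kappa$ is continuous from the $C^2$ topology on $\mA$ to the $C^0$ topology.
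\end{prop}

\begin{proof}
We have $\Phi(h)=\mR(g_\zeta)+\frac12Ph+\mathcal Q(h)$. Since $W\leq2$, the remainder satisfies
\[
\|\rho^2(\mathcal Q(h)-\mathcal Q(h'))\|_0\leq C\left(\|h\|_2+\|h'\|_2\right)\|h-h'\|_2
\]
for small $h,h'$. By \eqref{eq:E}, equation \eqref{eq:nonlinear} reads $Ph-\kappa\hat o=-2E-2\mathcal Q(h)$. Existence, uniqueness and the bound follow from Lemma \ref{lem:error}, Proposition \ref{prop:inverse} and the contraction principle.

Fix $n$ and let a sequence in $\mA$ converge to $\zeta$ in $C^2$. The corresponding solutions are precompact in $C^2\times C^0$. Each of their limits solves the problem for $\zeta$ with the same bounds, so that continuity follows from uniqueness.
\end{proof}

\subsection{Characteristic system}\label{sub:char}

\para It remains to choose $\zeta$ so that $\kappa=\zeta''$. We compute $\kappa$ in terms of the interaction
\[
\mN(\zeta)=4\zeta_*^{-2}\left(\zeta(s_1)\zeta(s_2)^2\,\nu_1+\zeta(s_2)\zeta(s_1)^2\,\nu_2\right).
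\]

\begin{prop}\label{prop:obstruction}
The function $\kappa$ of Proposition \ref{prop:nonlinear} can be written
\[
\kappa=4\zeta-\mN(\zeta)+\zeta_0f_1+f_2'',
\]
where $\|f_1\|_{L^1(\gamma)}\lesssim n^{-1/8}$ and $|f_2|+|f_2'|\lesssim n^{-1/4}\zeta_0$.
\end{prop}

\begin{proof}
We apply $\frac2{\pi^2}\Pi$ to both sides of \eqref{eq:nonlinear}. Call a function \emph{negligible} if it has the form $\zeta_0f_1$ with $\|f_1\|_{L^1}\lesssim n^{-1/8}$. As $|\gamma|=O(T)$, a pointwise bound $|f_1|\lesssim n^{-1/8}$ is sufficient.

\medskip\noindent\emph{Step 1: linearisation.} In a tube, write $g_\zeta+h=\hat g+q$. Lemma \ref{lem:error} and Proposition \ref{prop:nonlinear} give
\begin{equation}\label{eq:q}
|q|_2+\rho|\beta|\lesssim n^{-3}\varpi=n^{-1/4}\eps,\qquad \frac{|\zeta''|+|\kappa|}{\zeta}\lesssim\frac{n^{-3/20}}{\eps}.
\end{equation}
Fix a slice $\{s_0\}\times Z$, and let $\bar L$ and $\bar\delta^*$ be the operators of the product metric $ds^2+e_{\zeta(s_0)}$. This metric agrees with $\hat g$ on the slice. Moreover $\del_s\hat g=O(1)$, the derivative of $\del_s\hat g$ along $Z$ is $O(\rho^{-1})$, and $\del_s^2\hat g=O(1+|\zeta''|/\zeta)$. Hence on the slice
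\[
\Phi(h)=\Ric(\hat g)+2\hat g+\bar Lq+\bar\delta^*\beta+E',
\]
where, by \eqref{eq:q},
\[
|E'|\leq C\left(\rho^{-1}|q|_2+|\beta|\right)\left(1+\rho^{-1}|q|_2\right)+C|q|_2|\zeta''|/\zeta\lesssim n^{-1/4}.
\]
As $\int_Z|\hat o|\lesssim\zeta$, the function $\Pi E'$ is negligible. Also $\Pi\hat g=0$.

The cutoff $\chi_0$ changes the integrals \eqref{eq:o} and \eqref{eq:ricpair} by $O((\eps/d_0)^4)$ and $O((|\zeta''|+\zeta)(\eps/d_0)^4)$ respectively. Since $(\eps/d_0)^4=O(n^{-1/4}\eps)$, the resulting errors are negligible by \eqref{eq:q}. The terms in $\zeta''$ on the two sides of \eqref{eq:nonlinear} cancel, and up to negligible terms we are left with
\[
\kappa=\frac2{\pi^2}\,\Pi\left(\bar Lq+\bar\delta^*\beta\right).
\]

\medskip\noindent\emph{Step 2: integration by parts.} Let $q_Z$ and $\beta_Z$ be the restrictions of $q$ and $\beta$ to the slices. Let $\omega$ be the restriction of $q(\del_s,\cdot)$, and put $f=q(\del_s,\del_s)$. In terms of the operators of $Z$, the restriction of $\bar Lq+\bar\delta^*\beta$ to the slice is
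\[
Lq_Z-\tfrac12\Hess f+\delta^*(\del_s\omega+\beta_Z)-\tfrac12\del_s^2q_Z .
\]
Put $f_2=-\pi^{-2}\Pi q$. By \eqref{eq:q}, it satisfies the required bounds. The contribution of the last term above differs from $f_2''$ by terms in which a derivative falls on $\hat o$ or on $e_{\zeta}$. They are $\lesssim n^{-1/4}\zeta$, and hence negligible.

The other terms contribute
\begin{equation}\label{eq:annulus}
\frac2{\pi^2}\int_Z\langle q_Z,L^*\hat o\rangle-\tfrac12f\dv\dv\hat o-\langle\del_s\omega+\beta_Z,\dv\hat o\rangle .
\end{equation}
Since $L^*o=0$ and $\dv o=0$, the integrand is supported in the annulus $\{d_0\leq|x|\leq2d_0\}$, where $q=b+h$. The expression \eqref{eq:annulus} is linear in $(q,\beta)$, and is bounded by
\begin{equation}\label{eq:annbound}
C\zeta\,n^4\sup\left(|q|+d_0|\nabla q|+d_0|\beta|\right),
\end{equation}
the supremum being taken over the annulus. There $W=O(n^{-9/8})$, so the contribution of $h$ and $\beta$ is $\lesssim n^{4-3-9/8}\zeta=n^{-1/8}\zeta$.

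In the contribution of $b$, we may replace $e_\zeta$ by $e_0$ and $o$ by $2\zeta H$. Indeed the relative error is $O(n^{-3})$, while \eqref{eq:annbound} is $O(n\zeta)$. Passing to the double cover, we see that a summand $q_Z+fds^2$ of $b$ contributes
\[
\frac{2\zeta}{\pi^2}\,B(q_Z,f).
\]

\medskip\noindent\emph{Step 3: evaluation of the pairing.} The first term of \eqref{eq:b} equals its quadratic Taylor polynomial up to $O(d_0^4)$. By Corollary \ref{cor:pairing}(i), it contributes $4\zeta$ up to a negligible term.

The second term of \eqref{eq:b} vanishes unless $|s-s_i|=O(n^{-1/2})$ for some $i$, and it only involves the lines $\gamma_j$. For $|s-s_i|\leq1$, we compare it with
\[
b_i=\zeta(s_i)^2\sum_{j\neq0\text{ even}}H\big(x-(w_j(s),0)\big)+\zeta(s_{3-i})^2\sum_{j\text{ odd}}\bar H\big(x-(w_j(s),0)\big).
\]
The tensor $\bar H$ appears for odd $j$ because of Lemma \ref{lem:orientation}. If $|w_j(s)|\leq R/2$, then $a_j$ agrees on the annulus with the corresponding term of $b_i$ up to a relative error $O(n^{-1/2})$, in $C^1$ at scale $d_0$. This follows from \eqref{eq:H}, Lemma \ref{lem:lifts}(ii) and the bound $|\zeta'|\leq C\zeta$. In either sum, the remaining terms add up to $O(\zeta_*^2R^{-3}\ell^{-1})=O(n^{-9/2})$. By \eqref{eq:annbound}, the replacement produces an error
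\[
O\Big(n^{-1/2}\zeta\Big(1+n^4\zeta_*^2\sum_{j\neq0}|w_j(s)|^{-4}\Big)\Big).
\]
It is negligible, since $\int\sum_j|w_j(s)|^{-4}ds=O(\ell^{-3}|\theta|^{-1})=O(n^7)$ and $\zeta_*^2\asymp n^{-11}$.

By Corollary \ref{cor:pairing}(ii) and \eqref{eq:zetastar}, the tensor $b_i$ contributes
\[
-16\,\zeta(s)\,\zeta(s_{3-i})^2\sum_{j\text{ odd}}|w_j(s)|^{-6}=-4\zeta_*^{-2}\,\zeta(s)\,\zeta(s_{3-i})^2\,\nu_i(s)
\]
for $|s-s_i|\leq1$. Finally $\int|s-s_i|\nu_i=O(n^{-1})$. Up to negligible terms, we may therefore replace $\zeta(s)$ by $\zeta(s_i)$ and drop the restriction on $s$. The sum over $i$ is then $-\mN(\zeta)$.
\end{proof}

\para The linearisation of $\mN$ at $\zeta(s_1)=\zeta(s_2)=\zeta_*$ is the operator of rank two
\[
\mN'\psi=4\sum_{i=1,2}\left(\psi(s_i)+2\psi(s_{3-i})\right)\nu_i .
\]
The next lemma expresses the non-degeneracy of the characteristic system \eqref{eq:char}.

\begin{lem}\label{lem:ode}
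The operator $\mL\psi=-\psi''+4\psi-\mN'\psi$ is an isomorphism $C^2(\gamma)\to C^0(\gamma)$. If $\mL\psi=\zeta_0f_1+f_2''$, then
\[
|\psi|+|\psi'|\lesssim\Big(\|f_1\|_{L^1}+\sup_\gamma\frac{|f_2|+|f_2'|}{\zeta_0}\Big)\zeta_0 .
\]
\end{lem}

\begin{proof}
As $\mL$ has index zero, it suffices to prove the estimate. Since $|\zeta_0'|\leq2\zeta_0$, we have $\mG(s-s')\zeta_0(s')\leq C\zeta_0(s)$. Thus the function
\[
\psi_1=\mG*(\zeta_0f_1+f_2'')=\mG*(\zeta_0f_1+4f_2)-f_2
\]
satisfies the desired bound. The equation is equivalent to
\begin{equation}\label{eq:psi}
\psi=\psi_1+4\sum_{i=1,2}\left(\psi(s_i)+2\psi(s_{3-i})\right)\mG*\nu_i .
\end{equation}
The function $4\mG*\nu_i$ equals $1+O(n^{-1})$ at $s_i$ and $O(n^{-1})$ at $s_{3-i}$. Evaluating \eqref{eq:psi} at $s_1$ and $s_2$, we get
\[
\left[\begin{pmatrix}0&-2\\-2&0\end{pmatrix}+O(n^{-1})\right]\begin{pmatrix}\psi(s_1)\\ \psi(s_2)\end{pmatrix}=\begin{pmatrix}\psi_1(s_1)\\ \psi_1(s_2)\end{pmatrix}.
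\]
This bounds $\psi(s_1)$ and $\psi(s_2)$. We conclude from \eqref{eq:psi}, using $4\zeta_*\mG*\nu_i\leq\zeta_0$ and $|\mG'|\leq2\mG$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sub:proof}

\para As in \cite{kapouleas}, we remove the obstruction with Schauder's fixed point theorem. For $\zeta\in\mA$, let $\kappa$ be given by Proposition \ref{prop:nonlinear} and define
\[
\mF(\zeta)=\zeta+\mL^{-1}(\zeta''-\kappa).
\]
This map is continuous for the $C^2$ topology. Let us show that it preserves $\mA$. By Proposition \ref{prop:obstruction} and the definition of $\zeta_0$,
\[
\mL(\mF(\zeta)-\zeta_0)=\Big[\mN(\zeta)-4\zeta_*(\nu_1+\nu_2)-\mN'(\zeta-\zeta_0)\Big]-\zeta_0f_1-f_2'' .
\]
By \eqref{eq:zetazero} and Taylor's formula, the bracket is $O(n^{-1/5})\,\zeta_0\,(\nu_1+\nu_2)$. Lemma \ref{lem:ode} then gives
\[
|\mF(\zeta)-\zeta_0|+|\mF(\zeta)'-\zeta_0'|\lesssim n^{-1/8}\zeta_0 .
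\]
Furthermore,
\[
\mF(\zeta)''=\kappa+(4-\mN')(\mF(\zeta)-\zeta).
\]
The second term has norm $O(n\zeta_*)=O(n^{-9/2})$ for $\|\cdot\|_*$, so that $\|\mF(\zeta)''\|_*\lesssim n^{-3}$. Both bounds improve on the definition of $\mA$ by a power of $n$. Hence $\mF(\mA)\subset\mA$ for large $n$, and $\mF$ has a fixed point $\zeta$.

\para For this parameter $\kappa=\zeta''$, and so the metric $g=g_\zeta+h$ satisfies
\[
\Ric(g)+2g+\delta_g^*\beta=0 .
\]
We show that $\beta$ vanishes. All operators now refer to $g$, and the integral identities below extend by approximation to $C^2$ metrics and $C^1$ forms. Testing the contracted Bianchi identity against $\beta$ gives $\int2|\delta^*\beta|^2-(\dv\beta)^2=0$. By the Bochner formula, this means that
\[
0=\int_M|\nabla\beta|^2-\Ric(\beta,\beta)=\int_M|\nabla\beta|^2+2|\beta|^2+\langle\nabla_\beta\beta,\beta\rangle .
\]
As $|\beta|\lesssim n^{-3}W/\rho\lesssim n^{-1/4}$, the last term is absorbed by the first two, and $\beta=0$.

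Thus $g$ is an Einstein metric of class $C^{2,\alpha}$ with $\Ric(g)=-2g$. It is analytic in harmonic coordinates \cite{dk}, so its pull-back by a suitable diffeomorphism is a smooth Einstein metric on $M$. Finally, $|g-g_0|\lesssim n^{-3}$ outside the tubes, and the tubes have volume $O(Td_0^4)$ for both metrics. This gives the volume estimate and completes the proof. \qed

\end{document}
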